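\documentclass{article}
\usepackage{amsmath,amssymb,enumerate,geometry,hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sd}{\mathbb{S}^{d}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\sign}{\operatorname{sign}}
\newcommand{\vol}{\operatorname{vol}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}[theorem]{Assumption}

\title{Optimal discrepancy for rotated boxes and polytopes\\
by multiresolution thresholding}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The discrepancy of $N$ points in $[0,1]^d$ for a family of sets is the largest
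difference between the number of points in a set and $N$ times its volume. For
boxes in arbitrary orientation, Beck's bounds place the smallest possible
discrepancy between $N^{1/2-1/(2d)}$ and $N^{1/2-1/(2d)}\sqrt{\log N}$. We prove
that the lower bound is the true order for every $d\ge2$. Our upper bound holds
for all polytopes with a bounded number of facets, for every probability measure,
and for two-colorings of arbitrary point sets. It also determines the order of
the number of bits needed in a sign embedding of the sphere.
\end{abstract}

\tableofcontents

\section{Introduction}
Replacing a probability measure by a few points is a basic step in numerical
integration, range counting, and the quantization of signals (see, \emph{e.g.},
\cite{BC,MatBook}). The subject of this paper is the error of such a replacement
on polytopes. For a family $\cS$ of Borel subsets of $\R^d$, $d\ge2$, and a
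probability measure $\mu$, the smallest error that $N$ points can achieve is
\[
D(N,\cS,\mu)=\inf_{y_1,\dots,y_N}\ \sup_{S\in\cS}
\Big|\sum_{i=1}^N\ind_S(y_i)-N\mu(S)\Big|.
\]
Its combinatorial counterpart measures how evenly $n$ given points can be split
in two:
\[
\disc(n,\cS)=\max_{y_1,\dots,y_n}\ \min_{\chi\in\{-1,1\}^n}\ \max_{S\in\cS}
\Big|\sum_{i=1}^n\chi_i\ind_S(y_i)\Big|.
\]
Points may be repeated. Throughout we write
\[
\alpha=\frac12-\frac1{2d}.
\]

A classical case is that of the Lebesgue measure on $[0,1]^d$ and the family
$\mathcal R$ of rectangular boxes in arbitrary orientation. Schmidt
\cite{Schmidt} discovered that rotations force the discrepancy to grow like a
power of $N$. The bounds of Beck (see \cite{Beck87,BC}, where sets may be taken
modulo 1) are
\begin{equation}\label{eBeck}
N^{\alpha}\lesssim D(N,\mathcal R,\vol)\lesssim N^{\alpha}\sqrt{\log N}.
\end{equation}
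The same gap appears for convex polygons with a bounded number of sides
\cite{CT}, for intersections of two hemispheres \cite{Blum}, and for the
embeddings of the sphere used in one-bit sensing \cite{BL}. For arbitrary points,
the dual shatter function bound of \cite{MWW} gives
$\disc(n,\cS)\lesssim n^\alpha\sqrt{\log n}$ for boxes and simplices.
Matou\v{s}ek \cite{Mat95} removed the logarithm for half-spaces, which matches
the lower bounds of \cite{Alex,CMS}. His theorem gives the order $n^\alpha$ for
families described by $d$ real parameters. A rectangle in the plane already has
five. To our knowledge, the upper bound in \eqref{eBeck} has not been improved,
even for $d=2$.

We show that only the number of parameters of a single piece of the boundary
matters. The setting is the following.

\begin{assumption}\label{ass1}
\begin{enumerate}[\textup{(}{A1.}1\textup{)}]
\item $Z$ is a semialgebraic subset of $\R^d\times\R^d$, and
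$Z_a=\{y:\ (y,a)\in Z\}$ for $a\in\R^d$,
\item $k\ge1$, and $\cZ_k$ is the family of sets obtained from at most $k$ of the
$Z_a$ by unions, intersections, and complements.
\end{enumerate}
\end{assumption}

The unit sphere $\Sd$ of $\R^{d+1}$ has a semialgebraic injection into $\R^d$:
project stereographically, contract $\R^d$ into a ball, and send the pole outside
the ball. Hence $y$, $a$, or both may range over $\Sd$. In particular, the $Z_a$
can be the open half-spaces of $\R^d$, the open hemispheres of $\Sd$, or the
balls of a given radius. Balls and caps of arbitrary radius have $d+1$ parameters
and are not covered. For them, the removal of the logarithm is recorded as an
open question in \cite{BEGLM}, and we do not address it.

The main result, Theorem \ref{tUB}, is that $\disc(n,\cZ_k)\lesssim n^\alpha$ and
$D(N,\cZ_k,\mu)\lesssim N^\alpha$, uniformly in $\mu$. This closes the gap in
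\eqref{eBeck} and those in \cite{BL,Blum,CT}.

The proof has a parallel in the work of Gautier and Le Pennec \cite{GLP} on
recovering a density from the masses of hemispheres. They expand the unknown in a
localized multiresolution system, where few coefficients matter, and give each
coefficient a threshold scaled by its own standard deviation. Here a polytope is
a signed sum of products of a half-space and a vertical cylinder. We expand the
cylinder in a localized system. Since the points are arbitrary, we use a system
of Haar type built from the points in place of the needlets of \cite{GLP}. Few
coefficients are nonzero, and this makes the variance at level $j$ decay
geometrically. The usual factor $\sqrt{\log n}$ in the thresholds can then be
replaced by a factor which depends only on the level. The operator studied in
\cite{GLP} provides the matching lower bounds.

Several other ingredients are borrowed. Partial coloring with thresholds is due
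to \cite{Beck81,Spencer} and we use it in the form of \cite{LM}. Its combination
with chaining and the packing lemma is from \cite{Mat95}. Matchings with few
crossings come from \cite{CW} and were applied to discrepancy in \cite{MWW}.
Vertical cylinders have been used to save logarithmic factors in data structures
for simplex range searching \cite{CZ}. All proofs are collected in Section
\ref{sApp}.

\section{Preliminaries}
The relation $x\lesssim y$ means $x\le Cy$, and $x\simeq y$ means that
$x\lesssim y\lesssim x$. Unless stated otherwise, $C$ may depend on $d$ and on
the data in Assumptions \ref{ass1} and \ref{ass2}. It never depends on the
points, their number, or the measure. The symbol $|\cdot|$ stands for the
Euclidean norm of a vector and for the size of a finite set, $\triangle$ is the
symmetric difference, and $x\vee y=\max(x,y)$. Once points $y_1,\dots,y_n$ are
fixed, we identify a set $S$ with its trace $\{i:\ y_i\in S\}$ and view $\ind_S$
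as a vector of $\R^n$.

\subsection{Set systems}
The shatter function $\pi_\cS(m)$ is the largest number of traces of $\cS$ on $m$
points. The dual shatter function $\pi^*_\cS(m)$ is the largest number of
nonempty cells in the Venn diagram of $m$ sets of $\cS$. If
$\cS=\{S_a:\ a\in\R^q\}$ consists of the fibers of a semialgebraic subset of
$\R^p\times\R^q$, then
\begin{equation}\label{eShatter}
\pi_\cS(m)\le Cm^q\quad\text{and}\quad\pi^*_\cS(m)\le Cm^p.
\end{equation}
Indeed, $O(m)$ polynomials of bounded degree in $l$ variables have $O(m^l)$ sign
patterns (see \cite{BPR}). The same bounds hold for a finite union of such
families.

We use three published results. The first is the packing lemma of
\cite{Haussler}, and the second is the matching theorem of \cite{CW} as sharpened
by \cite{Haussler}. Both are proved in Chapter 5 of \cite{MatBook}.

\begin{lemma}\label{lPack}
Let $\cS$ be a family of subsets of a set of size $m$, with
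$\pi_\cS(l)\le C_0l^d$ for all $l\ge1$. For every $\delta>0$ there is a subfamily
of size at most $C_1(1\vee m/\delta)^d$ which contains, for every $S\in\cS$, a
set $S'$ with $|S\triangle S'|\le\delta$. The constant $C_1$ depends only on
$C_0$ and $d$.
\end{lemma}
We call such a subfamily a $\delta$-cover.

\begin{lemma}\label{lMatch}
Let $\cS$ be a family of subsets of a set of even size $m$, with
$\pi^*_\cS(l)\le C_0l^r$ for all $l\ge1$, where $r>1$. The set can be split into
pairs so that every $S\in\cS$ separates at most $C_2m^{1-1/r}$ pairs. The
constant $C_2\ge1$ depends only on $C_0$ and $r$.
\end{lemma}

The third is the main partial coloring lemma of \cite{LM}. There the coordinates
come within an arbitrarily small distance of $\pm1$, and the form below follows
by compactness.

\begin{lemma}\label{lLM}
Let $v_1,\dots,v_M\in\R^n$, $x^0\in[-1,1]^n$, and $c_1,\dots,c_M\ge0$ with
$\sum_l\exp(-c_l^2/16)\le n/16$. There exists $x\in[-1,1]^n$, with at least $n/2$
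coordinates in $\{-1,1\}$, such that $|\langle x-x^0,v_l\rangle|\le c_l|v_l|$ for
every $l$.
\end{lemma}

\subsection{The hemispherical operator}
Let $\sigma$ be the uniform probability measure on $\Sd$, $\|\cdot\|_p$ the norm
of ${\rm L}^p(\sigma)$, $\Delta$ the Laplacian of $\Sd$, and
\[
\cK h(y)=\int_{\Sd}\sign(x^\top y)h(x)\,d\sigma(x).
\]
On spherical harmonics of odd degree $l$, this operator is multiplication by a
number whose absolute value is of order $l^{-\nu}$, where $\nu=(d+1)/2$. This
gives the next statement (see \cite{Rubin} and Section 2.2 of \cite{GLP}, where
the sphere has dimension $d-1$).

\begin{proposition}\label{pK}
Every smooth odd function $f$ on $\Sd$ can be written as $f=\cK h$ with
$\|h\|_2\lesssim\|(-\Delta)^{\nu/2}f\|_2$.
\end{proposition}
The equality holds at every point because $\cK h$ is continuous. The degree of
ill-posedness $\nu$ is linked to our exponent by $\nu/d=1-\alpha$.

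\subsection{A localized expansion}
The upper bounds are proved for pairs of families of the following kind.

\begin{assumption}\label{ass2}
$\cA$ and $\cB$ are nonempty families of subsets of the same set, and there are
constants $C_0,V\ge1$ and $1<r<d$ such that, for all $m\ge1$,
\begin{enumerate}[\textup{(}i\textup{)}]
\item $\pi_\cA(m)\le C_0m^d$,
\item $\pi^*_\cB(m)\le C_0m^r$ and $\pi_\cB(m)\le C_0m^V$.
\end{enumerate}
\end{assumption}

The strict inequality $r<d$ is the source of the gain. It enters through the
number of nonzero coefficients in the next lemma.

\begin{lemma}\label{lExp}
Let $\cB$ be as in Assumption \ref{ass2}, fix $n$ points, and let $J$ be the
integer with $n\le2^J<2n$. There are cells $Q_{j,\xi}\subseteq\{1,\dots,n\}$, for
$0\le j\le J$ and $\xi\in\Xi_j$, such that every $B\in\cB$ has an expansion
\begin{equation}\label{eExp}
\ind_B=\sum_{j=0}^J\sum_{\xi\in\Xi_j}b_{j,\xi}(B)\ind_{Q_{j,\xi}},
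\qquad b_{j,\xi}(B)\in\{-1,0,1\},
\end{equation}
and, for every $j$,
\begin{enumerate}[\textup{(}i\textup{)}]
\item $|\Xi_j|\le2^j$, and the cells $Q_{j,\xi}$ are disjoint and of size at most
$m_j=2^{J-j}$,
\item for every $B$, at most $C_22^{j(1-1/r)}$ of the $b_{j,\xi}(B)$ are nonzero,
\item the vector $(b_{j,\xi}(B))_{\xi\in\Xi_j}$ takes at most $C_02^{jV}$ values
as $B$ ranges over $\cB$.
\end{enumerate}
\end{lemma}

\section{Reduction to products}
A triangle in the plane is, up to boundaries, a signed sum of the regions lying
above its three sides. Each region is the intersection of a half-plane and a
vertical strip. The half-plane has two parameters, and the strip only involves
one coordinate of the point. The same separation is possible in general.

\begin{proposition}\label{pRed}
Under Assumption \ref{ass1}, there are an integer $M$ and families $\cA$ and
$\cB$ of subsets of $\R^d$, which satisfy Assumption \ref{ass2} with $r=d-1/2$,
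such that, for every $S\in\cZ_k$, $\ind_S$ is a sum of at most $M$ functions
$\pm\ind_{A\cap B}$ with $A\in\cA$ and $B\in\cB$.
\end{proposition}

The identity holds at every point of $\R^d$, so no general position is required.
The sets of $\cB$ are cylinders over subsets of $\R^{d-1}$. They depend on many
parameters, but this only affects $V$, and hence the constants.

\section{Lower bounds}
For equal weights, lower bounds of the following order go back to
\cite{Alex,Beck87,BL,Blum}. We include a short proof based on Proposition
\ref{pK}. It allows arbitrary weights and produces sets which lie inside the
cube. For $x,x'\in\Sd$, let $H_x=\{y\in\Sd:\ x^\top y>0\}$ and
$W_{x,x'}=H_x\triangle H_{x'}$.

\begin{theorem}\label{tLB}
There is $c(d)>0$ such that, for all $N\ge1$, points $y_1,\dots,y_N$, and real
numbers $w_1,\dots,w_N$,
\[
\sup_{S\in\cS}\Big|\sum_{i=1}^Nw_i\ind_S(y_i)-\mu(S)\Big|\ge c(d)N^{\alpha-1}
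\]
in each of the following cases:
\begin{enumerate}[\textup{(}i\textup{)}]
\item $\mu$ is uniform on a hemisphere of $\Sd$ and $\cS$ is the family of the
$H_x$,
\item $\mu=\sigma$ and $\cS$ is the family of the $W_{x,x'}$,
\item $\mu$ is the Lebesgue measure on $[0,1]^d$ and $\cS$ is the family of
closed rotated boxes contained in $[0,1]^d$, or that of closed simplices
contained in $[0,1]^d$.
\end{enumerate}
\end{theorem}

As in the dense zone of \cite{GLP}, the difficult function is a sum of many
localized bumps at a single scale.

\section{Upper bounds by multiresolution thresholding}
Fix $n$ points and families satisfying Assumption \ref{ass2}. Multiplying
\eqref{eExp} by $\ind_A$ gives
\begin{equation}\label{eLevels}
\ind_{A\cap B}=\sum_{j=0}^Jg_{j,A,B},\qquad
g_{j,A,B}=\sum_{\xi\in\Xi_j}b_{j,\xi}(B)\ind_{A\cap Q_{j,\xi}}.
\end{equation}
We look for a coloring which is nearly orthogonal to all these vectors. A coarse
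part of them is cancelled exactly, and the rest is kept below thresholds.

\subsection{Linear constraints}\label{sLin}
Let $L=(128C_1)^{1/d}$ and
\[
\delta_j=L(j+1)^{2/d}m_j^{1-1/d}.
\]
For each cell with $|Q_{j,\xi}|>\delta_j$, take the $\delta_j$-cover of
$\{A\cap Q_{j,\xi}:\ A\in\cA\}$ given by Lemma \ref{lPack}. Let $E\subseteq\R^n$
be the span of the indicators of all the sets in all these covers. Let $P$ be the
orthogonal projector onto $E^\perp$, and
\[
F_j=\{Pg_{j,A,B}:\ A\in\cA,\ B\in\cB\}.
\]
The norm of a vector is the standard deviation of its scalar product with
independent random signs. The next lemma says that these standard deviations
decay geometrically with the level, while the covering numbers exceed $n$ only by
a factor which does not depend on $n$.

\begin{lemma}\label{lVar}
Let $\kappa=(1/r-1/d)/4$. There is a constant $C_3\ge1$ such that, with
$s_j=C_32^{-\kappa j}n^\alpha$,
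\begin{enumerate}[\textup{(}i\textup{)}]
\item $\dim E\le n/32$,
\item $|u|\le s_j$ for every $u\in F_j$,
\item for every $i\ge1$ there is $F_{j,i}\subseteq F_j$, of size at most
$C_0C_1n2^{(V+2d)(i+j)}$, such that every element of $F_j$ is within distance
$2^{-i}s_j$ of $F_{j,i}$.
\end{enumerate}
\end{lemma}

\subsection{Thresholds adapted to the level}\label{sThr}
Set $F_{j,0}=\{0\}$. The sets $F_j$ are finite, so there is $I\ge1$ such that
$F_{j,I}=F_j$ for all $j$. For $1\le i\le I$ and $u\in F_{j,i}$, choose a nearest
point $u'$ of $F_{j,i-1}$ and put $v_{j,i,u}=u-u'$. By Lemma \ref{lVar} (ii) and
(iii),
\begin{equation}\label{eLink}
|v_{j,i,u}|\le2^{1-i}s_j.
\end{equation}
For a large constant $\gamma$, we give this vector the threshold
\begin{equation}\label{eThr}
T_{j,i,u}=\gamma\sqrt{i+j}\,|v_{j,i,u}|.
\end{equation}
A union bound for independent signs would require $\sqrt{\log n+i+j}$ in place of
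$\sqrt{i+j}$. Lemma \ref{lLM} tolerates a number of constraints proportional to
$n$, and this absorbs the factor $n$ in Lemma \ref{lVar} (iii).

\begin{theorem}\label{tUB}
\begin{enumerate}[\textup{(}i\textup{)}]
\item Under Assumption \ref{ass2}, for every $n\ge1$,
\[
\disc\left(n,\{A\cap B:\ A\in\cA,\ B\in\cB\}\right)
\le C(C_0,V,r,d)\,n^{1/2-1/(2d)}.
\]
\item Under Assumption \ref{ass1}, for every $n\ge1$,
\[
\disc(n,\cZ_k)\le C(Z,k)\,n^{1/2-1/(2d)}.
\]
\item Under Assumption \ref{ass1}, for every Borel probability measure $\mu$ and
every $N\ge1$, there are points $y_1,\dots,y_N$ such that
\[
\sup_{S\in\cZ_k}\Big|\sum_{i=1}^N\ind_S(y_i)-N\mu(S)\Big|
\le C(Z,k)\,N^{1/2-1/(2d)}.
\]
They can be taken in any given Borel set of measure 1, and distinct if $\mu$ has
no atoms.
\end{enumerate}
\end{theorem}

By Theorem \ref{tLB} and the bound of \cite{Alex,CMS} for half-spaces, these
orders cannot be improved in general.

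\section{Applications}
We first return to \eqref{eBeck}.

\begin{corollary}\label{cBox}
Let $d\ge2$. Let $\cS$ be the family of boxes in arbitrary orientation, or that of
convex polytopes with at most $k$ facets, where $k\ge d+1$ is fixed. Then, for
the Lebesgue measure on $[0,1]^d$,
\[
D(N,\cS,\vol)\simeq N^{1/2-1/(2d)}\quad\text{and}\quad
\disc(n,\cS)\simeq n^{1/2-1/(2d)}.
\]
The points and the colorings which achieve the upper bounds can be chosen
independently of $k$.
\end{corollary}

In the plane, the dependence of the combinatorial discrepancy on the number of
sides can also be determined.

\begin{corollary}\label{cGon}
Let $\mathcal P_k$ be the family of intersections of at most $k$ closed
half-planes. For $1\le k\le n$, we have
$\disc(n,\mathcal P_k)\simeq k^{3/4}n^{1/4}$ with absolute constants.
\end{corollary}

In one-bit sensing, a vector $x\in\Sd$ is encoded by the $N$ bits
$\ind\{x^\top y_i>0\}$. The encoding has distortion at most $\delta$ if, for all
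$x$ and $x'$, the proportion of bits on which their codes differ is within
$\delta$ of $\arccos(x^\top x')/\pi$. The number of bits required is found in
\cite{BL} up to a power of $\log(1/\delta)$.

\begin{corollary}\label{cBit}
For fixed $d\ge2$ and $0<\delta<1$, the smallest $N\ge1$ for which there is an
encoding with distortion at most $\delta$ is of order $\delta^{-2d/(d+1)}$.
\end{corollary}

Finally, consider the version with several alternatives of the choice model in
\cite{GLP}. An agent with coefficients $\beta\in\Sd$ faces at most $k$
alternatives with characteristics $z_l\in\R^{d+1}$, and chooses $l$ if
$z_l^\top\beta>z_m^\top\beta$ for all $m\ne l$.

\begin{corollary}\label{cChoice}
Let $d,k\ge2$. For every distribution of $\beta$ and every $N\ge1$, there are $N$
equally likely types of agents which reproduce all choice probabilities, for all
characteristics, within $C(d,k)N^{-1/2-1/(2d)}$. When $\beta$ is uniform on a
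hemisphere, this order cannot be improved, even with unequal probabilities.
\end{corollary}

\section{Appendix}\label{sApp}
\subsection{A test function}
\begin{lemma}\label{lTest}
Let $U\subset\Sd$ be an open cap whose closure lies in an open hemisphere. Given
$N$ points of $\Sd$, there are a smooth function $g\ge0$, which is supported in
$U$ and vanishes at these points, and $h\in{\rm L}^2(\sigma)$ such that
\[
\int g\,d\sigma\gtrsim1,\qquad\|h\|_1\lesssim N^{1-\alpha},\qquad
\cK h(y)=g(y)-g(-y)\quad\text{for all }y\in\Sd.
\]
The constants depend only on $d$ and the radius of $U$.
\end{lemma}
\noindent{\bf Proof.}
For $\rho=cN^{-1/d}$ with $c$ small, $U$ contains $2N$ disjoint caps
$\{y:\ |y-\xi|<\rho\}$. Select $N$ of them which contain none of the points. Let
$\varphi:\R\to[0,1]$ be smooth, equal to 1 on $(-\infty,1/4]$ and to 0 on
$[1/2,\infty)$, and set
\[
g(y)=\sum_\xi\varphi\left(|y-\xi|^2/\rho^2\right),
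\]
the sum being over the selected centers. Then
$\int g\,d\sigma\gtrsim N\rho^d\gtrsim1$. The supports are disjoint, so the odd
function $f(y)=g(y)-g(-y)$ satisfies $\|f\|_2\lesssim1$ and
$\|\Delta^df\|_2\lesssim\rho^{-2d}$. Since $\nu\le2d$, H\"older's inequality
applied to the expansion of $f$ in spherical harmonics gives
$\|(-\Delta)^{\nu/2}f\|_2\lesssim\rho^{-\nu}\simeq N^{1-\alpha}$. We conclude by
Proposition \ref{pK} and $\|h\|_1\le\|h\|_2$.\hfill$\square$

\subsection{Proof of Lemma \ref{lExp}}
Extend the list of points to length $2^J$ by repeating one of them, and let
$R_J=\{1,\dots,2^J\}$. Suppose that $j\ge1$ and that a set $R_j$ of $2^j$ indices
has been defined. Split it into pairs by Lemma \ref{lMatch}, applied to the traces
of $\cB$. Put one index of each pair in $R_{j-1}$ and the other in $\Xi_j$. Write
$\xi'\in R_{j-1}$ for the partner of $\xi\in\Xi_j$. At the end, set $\Xi_0=R_0$.

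Define maps $p_j:R_J\to R_j$ as follows. The map $p_J$ is the identity. If
$p_j(l)\in R_{j-1}$, then $p_{j-1}(l)=p_j(l)$, and otherwise $p_{j-1}(l)$ is the
partner of $p_j(l)$. Every fiber of $p_j$ has $2^{J-j}$ elements. Hence the cells
\[
Q_{j,\xi}=p_j^{-1}(\xi)\cap\{1,\dots,n\},\qquad\xi\in\Xi_j,
\]
satisfy (i). Set $b_{0,\xi}(B)=\ind_B(y_\xi)$ and
$b_{j,\xi}(B)=\ind_B(y_\xi)-\ind_B(y_{\xi'})$ for $j\ge1$. For $j\ge1$ and
$l\le n$, we have
\[
\ind_B(y_{p_j(l)})-\ind_B(y_{p_{j-1}(l)})
=\sum_{\xi\in\Xi_j}b_{j,\xi}(B)\ind_{Q_{j,\xi}}(l),
\]
and summing over $j$ gives \eqref{eExp}. A coefficient of level $j\ge1$ is
nonzero exactly when $B$ separates the corresponding pair, and there is a single
coefficient at level 0. This proves (ii). The coefficients of level $j$ are
determined by the trace of $B$ on $R_j$, which proves (iii).

\subsection{Proof of Proposition \ref{pRed}}
Write $y=(z,t)\in\R^{d-1}\times\R$. For fixed $z$ and $a$, each boundary point of
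$\{t:\ (z,t)\in Z_a\}$ is a root of one of the polynomials defining $Z$ which
does not vanish identically in $t$. Hence there are at most $q$ boundary points,
where $q$ depends only on $Z$. Denote them by $\zeta_1(z,a)<\zeta_2(z,a)<\cdots$.
For $l\le q$, let
\[
A^{\ge}_{l,a}=\{(z,t):\ \zeta_l(z,a)\text{ exists and }t\ge\zeta_l(z,a)\},
\]
and define $A^>_{l,a}$ with a strict inequality. By the Tarski--Seidenberg
theorem, each of these conditions is semialgebraic in $(z,t,a)$. Let $\cA$
consist of these sets and of $\R^d$. Since $a\in\R^d$, \eqref{eShatter} gives
$\pi_\cA(m)\lesssim m^d$.

A set $S\in\cZ_k$ is obtained by applying one of finitely many Boolean functions
to $Z_{a_1},\dots,Z_{a_k}$. Fix this function. For fixed $z$, the function
$f(t)=\ind_S(z,t)$ is locally constant outside the finite set of the values
$\zeta_l(z,a_i)$. Summing over the distinct values $\zeta$, we get, for every $t$,
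\[
f(t)=f(-\infty)+\sum_\zeta\big(f(\zeta)-f(\zeta-)\big)\ind\{t\ge\zeta\}
+\sum_\zeta\big(f(\zeta+)-f(\zeta)\big)\ind\{t>\zeta\}.
\]
Assign each $\zeta$ to the first pair $(i,l)$, in lexicographic order, such that
$\zeta=\zeta_l(z,a_i)$. Give zero coefficients to the other pairs. This yields
\begin{equation}\label{eJump}
\ind_S(z,t)=c_0(z)+\sum_{i=1}^k\sum_{l=1}^q
\Big(c^{\ge}_{i,l}(z)\ind_{A^{\ge}_{l,a_i}}(z,t)
+c^{>}_{i,l}(z)\ind_{A^{>}_{l,a_i}}(z,t)\Big).
\end{equation}
Each coefficient $c$ takes its values in $\{-1,0,1\}$. By the Tarski--Seidenberg
theorem again, it is a semialgebraic function of $(z,a_1,\dots,a_k)$.

Let $\cB$ consist of the cylinders $\{z:\ c(z)=1\}\times\R$ and
$\{z:\ c(z)=-1\}\times\R$, for all coefficients, Boolean functions, and
parameters. Their bases form finitely many semialgebraic families in $\R^{d-1}$
with $kd$ parameters. By \eqref{eShatter}, we have
$\pi^*_\cB(m)\lesssim m^{d-1}\le m^{d-1/2}$ and $\pi_\cB(m)\lesssim m^{kd}$.
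Since $1<d-1/2<d$, Assumption \ref{ass2} holds. Substituting
$c=\ind\{c=1\}-\ind\{c=-1\}$ in \eqref{eJump} gives the result with $M=2+4kq$.

\subsection{Proof of Theorem \ref{tLB}}
Let $\eta=\sum_iw_i\delta_{y_i}-\mu$, where $\delta_y$ is the Dirac mass at $y$,
and let $\varepsilon=\sup_{S\in\cS}|\eta(S)|$.

\subsubsection{The sphere}
In case (i), apply Lemma \ref{lTest} to the $2N$ points $\pm y_i$ and the cap of
angular radius $\pi/4$ around the pole of the hemisphere. We have
$\int\sign(x^\top y)\,d\eta(y)=\eta(H_x)-\eta(H_{-x})$, so Fubini's theorem gives
\[
1\lesssim\int g\,d\mu=\Big|\int\cK h\,d\eta\Big|\le2\varepsilon\|h\|_1
\lesssim\varepsilon N^{1-\alpha}.
\]

In case (ii), call $x$ generic if it is orthogonal to none of the $y_i$. Almost
every $x$ is generic. For generic $x$ and $e$, the identity
\[
\sign(x^\top y)\sign(e^\top y)=\ind_{W_{e,-e}}(y)-2\ind_{W_{x,e}}(y)
\]
holds at the $y_i$ and for $\sigma$-almost every $y$. The integral of this
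function against $\eta$ is thus at most $3\varepsilon$ in absolute value. Fix a
generic $e$. Apply Lemma \ref{lTest} to the points $\pm y_i$ and the cap of
angular radius $\pi/4$ around $e$. Then $\sign(e^\top y)\cK h(y)=g(y)+g(-y)$, and
therefore
\[
1\lesssim2\int g\,d\sigma=\Big|\int\sign(e^\top y)\cK h(y)\,d\eta(y)\Big|
\le3\varepsilon\|h\|_1\lesssim\varepsilon N^{1-\alpha}.
\]

\subsubsection{The cube}
Consider boxes first. Let $\rho=1/(4\sqrt d)$ and let $o$ be the center of the
cube. Fix a smooth function $\theta$ which equals 1 on the ball $B(o,\rho/2)$ and
has compact support in the open ball $B(o,\rho)$. Let
$\iota(y)=(1,y)/|(1,y)|\in\Sd$. Apply Lemma \ref{lTest} to the points
$\iota(y_i)$ and a fixed cap contained in $\iota(B(o,\rho/2))$. Then
$g\circ\iota=\theta\cdot(\cK h)\circ\iota$. Writing $x=(x_0,\tilde x)$, we obtain
\begin{equation}\label{eCube}
1\lesssim\Big|\int g\circ\iota\,d\eta\Big|
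\le\int|h(x)|\,\Big|\int\theta(y)\sign(x_0+\tilde x^\top y)\,d\eta(y)\Big|
\,d\sigma(x).
\end{equation}
For almost every $x$, we have $\tilde x\ne0$ and the hyperplane
$x_0+\tilde x^\top y=0$ contains none of the $y_i$. Take orthonormal coordinates
centered at $o$ whose first axis is parallel to $\tilde x$. In these coordinates,
\[
\theta=\int_{[-\rho,\rho]^d}\partial_1\cdots\partial_d\theta(t)\,
\ind_{[t_1,\rho]\times\cdots\times[t_d,\rho]}\,dt,
\]
and the derivative is bounded independently of $x$. The boxes in this formula lie
within distance $1/4$ of $o$, and the hyperplane cuts each of them into at most
two boxes. The inner integral in \eqref{eCube} is therefore $O(\varepsilon)$, and
$1\lesssim\varepsilon N^{1-\alpha}$.

For simplices, triangulate each of these boxes. By inclusion and exclusion, its
indicator is a signed sum of a bounded number of indicators of closed simplices
in the interior of the cube. Each one of lower dimension is contained in
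full-dimensional simplices which are arbitrarily close to it, so its
$\eta$-measure is also at most $\varepsilon$ in absolute value. The argument for
boxes then applies.

\subsection{Proof of Lemma \ref{lVar}}
\noindent{\em The dimension.} The cover attached to a cell of level $j$ has at
most
\[
C_1(m_j/\delta_j)^d=\frac{m_j}{128(j+1)^2}
\]
members. Since $|\Xi_j|m_j\le2^J<2n$ and $\sum_{j\ge0}(j+1)^{-2}<2$, we get
$\dim E\le n/32$.

\medskip\noindent{\em The norms.} Fix $j$, $A$, and $B$. If
$|Q_{j,\xi}|>\delta_j$, let $A_\xi$ be a member of the cover of this cell such
that $|(A\cap Q_{j,\xi})\triangle A_\xi|\le\delta_j$. Otherwise, the same
inequality holds with $A_\xi=\emptyset$. The vector
$w=\sum_\xi b_{j,\xi}(B)\ind_{A_\xi}$ belongs to $E$. The cells of level $j$ are
disjoint, so Lemma \ref{lExp} (ii) gives
\begin{align*}
|Pg_{j,A,B}|^2\le|g_{j,A,B}-w|^2
&=\sum_{\xi\in\Xi_j}b_{j,\xi}(B)^2\,|(A\cap Q_{j,\xi})\triangle A_\xi|\\
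&\le C_22^{j(1-1/r)}L(j+1)^{2/d}\left(2n2^{-j}\right)^{1-1/d}\\
&\le2C_2L(j+1)^{2/d}2^{-4\kappa j}n^{2\alpha}.
\end{align*}
As $\kappa>0$, the sequence $(j+1)^{2/d}2^{-2\kappa j}$ is bounded. This proves
(ii) for a suitable $C_3$.

\medskip\noindent{\em The covering numbers.} For fixed $B$, we have
\[
|Pg_{j,A,B}-Pg_{j,A',B}|^2\le|g_{j,A,B}-g_{j,A',B}|^2\le|A\triangle A'|.
\]
Take a $\delta$-cover of the traces of $\cA$ on all $n$ points, with
$\delta=4^{-i}s_j^2$. Let $F_{j,i}$ consist of the vectors $Pg_{j,A',B}$ with $A'$
in this cover and $B\in\cB$. It has the required approximation property. Because
$C_3\ge1$, $\kappa<1$, and $1-2\alpha=1/d$,
\[
1\vee\frac n\delta\le n^{1/d}4^{i+j}.
\]
By Lemmas \ref{lPack} and \ref{lExp} (iii),
$|F_{j,i}|\le C_02^{jV}C_1n4^{d(i+j)}$, which proves (iii).

\subsection{A partial coloring inequality}
\begin{lemma}\label{lPartial}
Under Assumption \ref{ass2}, for any $n$ points and any $x^0\in[-1,1]^n$, there
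is $x\in[-1,1]^n$, with at least $n/2$ coordinates in $\{-1,1\}$, such that
\[
|\langle x-x^0,\ind_{A\cap B}\rangle|\le C_4n^\alpha
\quad\text{for all }A\in\cA,\ B\in\cB.
\]
The constant $C_4$ depends only on $C_0$, $V$, $r$, and $d$.
\end{lemma}
\noindent{\bf Proof.}
We apply Lemma \ref{lLM} to a basis of $E$, with $c_l=0$, and to the vectors
$v_{j,i,u}$ of Section \ref{sThr}, with $c_l=\gamma\sqrt{i+j}$. Put
$\tau=2^{V+2d}\exp(-\gamma^2/16)$ and take $\gamma$ such that $\tau<1$. By Lemma
\ref{lVar} (i) and (iii),
\[
\sum_l\exp(-c_l^2/16)\le\frac n{32}+C_0C_1n\sum_{j\ge0}\sum_{i\ge1}\tau^{i+j}
=\frac n{32}+\frac{C_0C_1\tau}{(1-\tau)^2}\,n.
\]
This is at most $n/16$ when $\gamma$ is a large enough constant. We obtain
$x\in[-1,1]^n$, with at least $n/2$ coordinates in $\{-1,1\}$, such that
$x-x^0\in E^\perp$ and $|\langle x-x^0,v_{j,i,u}\rangle|\le T_{j,i,u}$ for all
$j$, $i$, and $u$.

Starting from an element of $F_j=F_{j,I}$ and following the nearest points down
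to $F_{j,0}=\{0\}$, we write it as $\sum_{i=1}^Iv_{j,i,u_i}$ with
$u_i\in F_{j,i}$. By \eqref{eLevels}, \eqref{eLink}, and \eqref{eThr},
\[
|\langle x-x^0,\ind_{A\cap B}\rangle|
=\Big|\sum_{j=0}^J\langle x-x^0,Pg_{j,A,B}\rangle\Big|
\le2\gamma C_3n^\alpha\sum_{j\ge0}\sum_{i\ge1}\sqrt{i+j}\,2^{-i-\kappa j}.
\]
The last series converges.\hfill$\square$

\subsection{Proof of Theorem \ref{tUB}}
\subsubsection{Colorings}
Start from the zero vector. At each step, keep the coordinates which are already
in $\{-1,1\}$, and apply Lemma \ref{lPartial} to the remaining points with their
current values as $x^0$. The cells and the thresholds are built anew for these
points. After $t$ steps at most $2^{-t}n$ points remain, so the process ends with
some $\chi\in\{-1,1\}^n$. Since $\alpha>0$,
\[
|\langle\chi,\ind_{A\cap B}\rangle|\le C_4\sum_{t\ge0}(2^{-t}n)^\alpha
\lesssim n^\alpha.
\]
This is (i). Together with Proposition \ref{pRed}, it gives (ii).

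\subsubsection{Measures}
We use the standard halving argument (see \cite{MatBook}). For a finite list $Y$
of points, let $\mu_Y$ be its empirical probability measure. Suppose that $Y$ has
length $2m$ and color it by (ii). The whole space belongs to $\cZ_k$, so changing
$O(m^\alpha)$ signs makes the two color classes equal in size, and the
discrepancy is still $O(m^\alpha)$. One class is a list $Y'$ of length $m$ such
that
\begin{equation}\label{eHalf}
\sup_{S\in\cZ_k}|\mu_{Y'}(S)-\mu_Y(S)|\lesssim m^{\alpha-1}.
\end{equation}

Let $N=2^p$. The family $\cZ_k$ is a finite union of semialgebraic families, and
its shatter function is polynomially bounded. By the uniform law of large numbers
\cite{VC}, the first $2^q$ terms $Y$ of an i.i.d. sequence with law $\mu$ satisfy
$\sup_{S\in\cZ_k}|\mu_Y(S)-\mu(S)|\le1/N$ for all large $q$, almost surely. Halve
such a list until its length is $N$. By \eqref{eHalf} and $\alpha<1$, the total
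error is at most
\[
\frac1N+C\sum_{l\ge p}2^{l(\alpha-1)}\lesssim N^{\alpha-1}.
\]
For general $N$, join the lists obtained for the powers $2^p$ in the binary
expansion of $N$. The errors in the counts add up to
$O(\sum_{2^p\le N}2^{p\alpha})=O(N^\alpha)$. If these lists are drawn from
independent sequences, the last assertion of (iii) holds almost surely.

\subsection{Proofs of the corollaries}
\noindent{\em Corollary \ref{cBox}.} Let the $Z_a$ be the open half-spaces. Every
relatively open simplex, of any dimension, belongs to $\cZ_{2d}$. A convex
polytope with at most $k$ facets is a disjoint union of at most $C(d,k)$ such
simplices. Theorem \ref{tUB} for $\cZ_{2d}$ thus gives the upper bounds for all
$k$ at once. The lower bound on $D$ is Theorem \ref{tLB} (iii) with $w_i=1/N$. On
a finite set, the trace of a half-space is the trace of a box and of a simplex.
The lower bound on $\disc$ therefore follows from the bound
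$\disc(n,\text{half-spaces})\gtrsim n^\alpha$ of \cite{Alex,CMS}.

\medskip\noindent{\em Corollary \ref{cGon}.} For the upper bound, cancel repeated
points in pairs by giving them opposite signs. Rotate the plane so that the other
points have distinct abscissas. Split the plane into $k$ vertical strips, each
with at most $\lceil n/k\rceil$ points, and color each strip by Theorem \ref{tUB}
(ii) for combinations of four half-planes. Consider a set of $\mathcal P_k$. A
perturbation which preserves its trace makes all its bounding lines nonvertical.
Its upper and lower envelopes have at most $k$ breakpoints in total. Cutting at
these abscissas and between the strips gives at most $2k$ disjoint pieces. Each
piece lies in one strip and is an intersection of at most four open or closed
half-planes. The discrepancy is thus $O(k(n/k)^{1/4})$.

For the lower bound, let $m=\lfloor n/k\rfloor$ and take a list $Y$ of $m$ points
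whose discrepancy for half-planes is at least $cm^{1/4}$. Fix finitely many lower
half-planes $\{(u,v):\ v\le au+b\}$ which realize all the traces of lower
half-planes on $Y$, including $\emptyset$ and $Y$. The trace of any half-plane is
one of these or the complement of one. For every coloring of $Y$, the largest and
the smallest sums of signs over the fixed half-planes therefore differ by at
least $cm^{1/4}$.

For $i=1,\dots,k$, map $Y$ and these half-planes by
\[
(u,v)\mapsto(i+\epsilon u,\ -i^2-2i\epsilon u+\epsilon^2v).
\]
As $\epsilon\to0$, the $i$th copy of $Y$ shrinks to $(i,-i^2)$, and the bounding
lines tend to the tangent of the parabola $v=-u^2$ at this point. For small
$\epsilon>0$, each half-plane attached to one copy contains all the other copies.
Place the remaining $n-km$ points so low that they belong to all the half-planes.
Given a coloring, choose for each copy a half-plane which maximizes the sum of
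signs on that copy, and intersect these $k$ half-planes. Do the same with
minimizers. The sums over the two resulting sets of $\mathcal P_k$ differ by at
least $ckm^{1/4}$, so one of them has absolute value at least $ckm^{1/4}/2$.

\medskip\noindent{\em Corollary \ref{cBit}.} The codes of $x$ and $x'$ differ in
the $i$th bit exactly when $y_i\in W_{x,x'}$, and
$\sigma(W_{x,x'})=\arccos(x^\top x')/\pi$. The set $W_{x,x'}$ is a combination of
two hemispheres. By Theorem \ref{tLB} (ii) and Theorem \ref{tUB} (iii), the best
distortion with $N$ bits is of order $N^{\alpha-1}=N^{-(d+1)/(2d)}$.

\medskip\noindent{\em Corollary \ref{cChoice}.} The set of coefficients for which
a given alternative is chosen is empty or an intersection of at most $k-1$ open
hemispheres, so Theorem \ref{tUB} (iii) applies. Two alternatives already produce
every hemisphere, and the lower bound is Theorem \ref{tLB} (i).

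\end{document}
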